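\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[One square and five cubes]{The asymptotic formula for sums of one square and five cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R(n)$ be the number of ways to write $n$ as the sum of a square and five cubes of positive integers. Watson proved that $R(n)>0$ for large $n$, Vaughan proved that $R(n)\gg n^{7/6}$, and Wooley proved the expected asymptotic outside a very sparse set of $n$. We prove it for all $n$, in the form
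$$
R(n)=\frac{\Gamma(3/2)\Gamma(4/3)^5}{\Gamma(13/6)}\mathfrak{S}(n)n^{7/6}+O_\eps(n^{7/6-1/504+\eps}).
$$
Here $\mathfrak{S}(n)\asymp 1$ is the singular series. We also obtain the corresponding formulae for one square and nine fourth powers, and for one square and fifteen fifth powers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The circle method applied to a square and $k$th powers}
For $k\geq 3$ let $R_{k,s}(n)$ be the number of solutions in positive integers of
\begin{align}\label{equation}
n=y^2+x_1^k+\dots+x_s^k.
\end{align}
When $s$ is not too small, the circle method predicts that
\begin{align}\label{expected}
R_{k,s}(n)\sim \frac{\Gamma(3/2)\Gamma(1+1/k)^s}{\Gamma(1/2+s/k)}\mathfrak{S}_{k,s}(n)n^{s/k-1/2}.
\end{align}
Here, with $e(z):=e^{2\pi iz}$,
$$
\mathfrak{S}_{k,s}(n):=\sum_{q=1}^\infty q^{-s-1}\sum_{\substack{a \bmod q\\ (a,q)=1}}\ \sum_{y,x_1,\dots,x_s \bmod q}e\left(\frac{a(y^2+x_1^k+\dots+x_s^k-n)}{q}\right).
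$$

For cubes, \eqref{expected} was proved for $s\geq 7$ by Stanley \cite{Stanley} in 1930 and for $s=6$ by Sinnadurai \cite{Sinnadurai} in 1965; see also Hooley \cite{Hooley81}. For $s=5$ the classical estimates bound the minor arcs by $O(n^{7/6+\eps})$, while the main term has order $n^{7/6}$. Watson \cite{Watson} showed by another route that $R_{3,5}(n)>0$ for large $n$, and Vaughan \cite{Vaughan86} obtained a lower bound of the correct order. The asymptotic formula is singled out as an open problem by Wooley \cite{WooleySlim}, who proved it with $O(N^\eps)$ exceptions $n\leq N$.

We settle this problem, with a power saving, and reduce the number of variables required for $k=4$ and $k=5$ as well.

\subsection{Statement of results}
Define $s_k$ and $\delta_k$ by the table
$$
\begin{array}{c|ccc}
k & 3&4&5\\ \hline
s_k & 5&9&15\\
\delta_k & 1/504 & 5/1008 & 1/1155
\end{array}
$$

\begin{thm}\label{thm:main}
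Let $k\in\{3,4,5\}$, let $s\geq s_k$ and let $\eps>0$. For all $n\geq 1$ one has
$$
R_{k,s}(n)=\frac{\Gamma(3/2)\Gamma(1+1/k)^s}{\Gamma(1/2+s/k)}\mathfrak{S}_{k,s}(n)n^{s/k-1/2}+O_{s,\eps}(n^{s/k-1/2-\delta_k+\eps}),
$$
and $\mathfrak{S}_{k,s}(n)\asymp_s 1$.
\end{thm}

The theorem is unconditional. We have not tried to make $\delta_k$ as large as possible.

\subsection{Remarks on related literature}
Br\"udern and Kawada \cite{BK} studied \eqref{equation} for general $k$; a recent summary is in the introduction of \cite{ZLX}. The formula \eqref{expected} is known for $s\geq 2^{k-1}+2$, and the main result of \cite{BK} is the borderline case $s=2^{k-1}+1$ for $k=5$. Thus the smallest values of $s$ that we have found in the literature for $k=3,4,5$ are $6,10,17$. Theorem \ref{thm:main} covers the borderline cases for $k=3,4$ and goes two variables below the borderline for $k=5$.

Our proof combines two mean value estimates. The first, Theorem \ref{thm:fourth}, is a Kloosterman refinement for the fourth moment of a Weyl sum over wide major arcs. For smoothed cubic sums an estimate of this shape is due to Br\"udern \cite{Bruedern}, and the treatment of the complete sums follows the pattern of Heath-Brown \cite{HB} and Hooley \cite{Hooley86}. We need it with a sharp cutoff and in degrees $4$ and $5$ as well as $3$.

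The second, Theorem \ref{thm:high}, bounds the $k(k+1)$st moment over minor arcs. It is deduced from the main conjecture in Vinogradov's mean value theorem, proved by Wooley \cite{WooleyCubic} for $k=3$ and by Bourgain, Demeter and Guth \cite{BDG} for $k\geq 4$. Gaining a power of $P$ in such a deduction by averaging over translations of the variable is an idea of Wooley \cite{WooleyAsymp}. The argument below averages over dilations too. That device is not ours either; shifts by products go back to Vinogradov \cite{Vinogradov}. We claim no priority for Theorem \ref{thm:high}, but we prove it in full because we know of no published statement that suffices here.

\subsection{Sketch of the proof}
Take $k=3$ and $s=5$. Put $P=n^{1/3}$ and let $f$ and $g$ be the cubic and quadratic Weyl sums, so that
$$
R_{3,5}(n)=\int_0^1 g(\alpha)f(\alpha)^5e(-n\alpha)\,d\alpha.
$$
The main term has order $P^{7/2}$. Say that $\alpha$ has height $Q$ if the least value of $q+n|q\alpha-a|$ is about $Q$. Ignoring factors $P^\eps$, at such a point $g$ is $O(P^{3/2}Q^{-1/2})$, and $f$ differs from its major arc approximation by a remainder $E=O(Q^{1/2})$. The two powers of $Q$ cancel. Together with $\int|f|^4\ll P^2$ this gives $P^{7/2}$ at every height, so a saving is needed throughout a long range of $Q$.

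Poisson summation writes $E$ as a sum over nonzero frequencies $b$. After expanding $|E|^4$ and summing over $a$, we meet complete sums $T(q,\bb)$ that are multiplicative in $q$. Their size depends on whether $\bb$ lies on the dual of the surface $x_1^3+x_2^3=x_3^3+x_4^3$. Off the dual surface the Euler factors at good primes save $q^{1/2}$. On it we save nothing, but it has few integral points. These two cases produce the two terms in
$$
\int_{\text{height}\,\leq Q}|E|^4\,d\alpha\ll P^{-3}(Q^{7/2}+Q^2P^2),
$$
which handles $Q\leq P^{10/7-\eps}$.

For large heights we split $f$ into progressions $x=r+py$ with $p\asymp P^{1/3}$. Each of the roughly $P^{4/3}$ pairs $(p,r)$ turns $\alpha x^3$ into a cubic polynomial in $y$, and these polynomials are well spaced. Vinogradov's mean value theorem then bounds the twelfth moment of $f$ by $P^{23/3}$, which handles $Q\geq P^{17/12+\eps}$. The two ranges overlap because $17/12<10/7$.

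\subsection{Outline of the paper}
Section \ref{sec:notation} fixes notation and lists the classical estimates that we quote. In \S \ref{sec:asymptotic} we state the two mean value estimates and deduce Theorem \ref{thm:main}, taking for granted the results of the later sections. Those sections use nothing from \S \ref{sec:asymptotic}.

The local input for the fourth moment occupies the next three sections. We treat the oscillatory integrals in \S \ref{sec:arch}, the complete sums to general moduli in \S \ref{sec:nonarch}, and the complete sums at good primes in \S \ref{sec:unram}. The high moment is estimated in \S \ref{sec:high}.

\section{Notation}\label{sec:notation}

\subsection{Conventions}
Throughout, $k\in\{3,4,5\}$, the integer $n$ is large, and
$$
P:=n^{1/k},\qquad K:=k(k+1).
$$
Implied constants may depend on $s$ and $\eps$, and the value of $\eps>0$ may change from line to line. The letter $p$ denotes a prime and $v_p$ the corresponding valuation. We write $\TT:=\RR/\ZZ$, and $\|z\|$ is the distance from $z$ to $\ZZ$. A star on a sum over $a \bmod q$ restricts it to $(a,q)=1$.

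\subsection{Weyl sums and heights}
For $j\in\{2,k\}$ put
\begin{align*}
f_j(\alpha)&:=\sum_{1\leq x\leq n^{1/j}}e(\alpha x^j), &
I_j(\beta)&:=\int_0^{n^{1/j}}e(\beta x^j)\,dx,\\
S_j(q,a,b)&:=\sum_{x \bmod q}e\left(\frac{ax^j+bx}{q}\right), &
f_j^*(q,a,\beta)&:=q^{-1}S_j(q,a,0)I_j(\beta).
\end{align*}
We abbreviate $f:=f_k$, $g:=f_2$, $f^*:=f_k^*$, $g^*:=f_2^*$ and $S:=S_k$.

The \emph{height} of $\alpha\in\TT$ is
$$
H(\alpha):=\min\{q+n|q\alpha-a| : q\geq 1,\ a\in\ZZ\}.
$$
Dirichlet's theorem gives $H(\alpha)\leq 2n^{1/2}$. To each $\alpha$ we attach the minimizing pair with $q$ least, and write $\alpha=a/q+\beta$. Then $(a,q)=1$ and $H(\alpha)=q(1+n|\beta|)$. In this way $f^*$ and $g^*$ become functions of $\alpha$, and we set
$$
E(\alpha):=f(\alpha)-f^*(\alpha).
$$
The set where $H(\alpha)\leq Q$ has measure at most $2Q^2/n$.

\subsection{Classical estimates}
By \cite[Theorem 4.1]{VaughanBook}, for $j\in\{2,k\}$,
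\begin{align}\label{approx}
f_j(\alpha)-f_j^*(\alpha)\ll n^\eps H(\alpha)^{1/2}.
\end{align}
We have $I_j(\beta)\ll n^{1/j}(1+n|\beta|)^{-1/j}$, and $S_2(q,a,0)\ll q^{1/2}$ for $(a,q)=1$. Since $H(\alpha)\leq 2n^{1/2}$, it follows that
\begin{align}\label{gbound}
g^*(q,a,\beta)\ll \frac{n^{1/2}}{q^{1/2}(1+n|\beta|)^{1/2}},\qquad g(\alpha)\ll \frac{n^{1/2+\eps}}{H(\alpha)^{1/2}}.
\end{align}

By \cite[Lemmas 4.3--4.5]{VaughanBook}, for $(a,q)=1$ one has $q^{-1}S(q,a,0)\ll w(q)$. Here $w$ is the multiplicative function with
$$
w(p^{uk+1})=kp^{-u-1/2},\qquad w(p^{uk+v})=p^{-u-1}\qquad (u\geq 0,\ 2\leq v\leq k).
$$
If $s\geq k+2$, the Euler factors of $\sum_q qw(q)^s$ are $1+O(p^{-3/2})$. Hence
\begin{align}\label{starmoment}
\sum_{q=1}^\infty\ \sideset{}{^*}\sum_{a \bmod q}\int_\RR|f^*(q,a,\beta)|^s\,d\beta\ll P^s/n\qquad (s\geq k+2).
\end{align}

We also quote two results of Hua \cite[Lemmas 4.1 and 2.5]{VaughanBook}:
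\begin{align}
S(q,a,b)&\ll q^{1/2+\eps}(q,b) &&\text{if }(a,q)=1,\label{HuaS}\\
\int_\TT|f(\alpha)|^{2^j}\,d\alpha&\ll P^{2^j-j+\eps} &&\text{if }1\leq j\leq k.\label{Hua}
\end{align}
Finally, Vinogradov's mean value theorem \cite{WooleyCubic,BDG} gives
\begin{align}\label{VMVT}
\int_{\TT^k}\Big|\sum_{|y|\leq Y}e(\theta_1y+\dots+\theta_ky^k)\Big|^K\,d\theta\ll Y^{K/2+\eps}\qquad (Y\geq 1).
\end{align}

\subsection{Local notation}
Fix a smooth function $W:\RR\to[0,1]$ that is supported in $[0,\lfloor P\rfloor+1]$, equals $1$ on $[1,\lfloor P\rfloor]$, is monotone on the two remaining unit intervals, and has $W',W''\ll 1$. Put
$$
J(\beta,\theta):=\int_\RR W(x)e(\beta x^k-\theta x)\,dx.
$$

For $\bb=(b_1,\dots,b_4)\in\ZZ^4$ let
$$
\Phi(\xx):=x_1^k+x_2^k-x_3^k-x_4^k,\qquad L_\bb(\xx):=b_1x_1+b_2x_2-b_3x_3-b_4x_4,
$$
and
\begin{align*}
T(q,\bb)&:=q^{-2}\sideset{}{^*}\sum_{a \bmod q}S(q,a,b_1)S(q,a,b_2)\overline{S(q,a,b_3)S(q,a,b_4)}\\
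&\phantom{:}=q^{-2}\sideset{}{^*}\sum_{a \bmod q}\ \sum_{\xx \bmod q}e\left(\frac{a\Phi(\xx)+L_\bb(\xx)}{q}\right).
\end{align*}
For coprime $q_1,q_2$ the Chinese remainder theorem gives
\begin{align}\label{CRT}
S(q_1q_2,a,b)=S(q_1,aq_2^{k-1},b)S(q_2,aq_1^{k-1},b).
\end{align}
Therefore $T(q,\bb)$ is multiplicative in $q$.

Let $\Delta(\bb)\in\ZZ[\bb]$ be the norm of $L_\bb(\xi)$ from the finite free $\ZZ[\bb]$-algebra
$$
\ZZ[\bb][\xi_1,\dots,\xi_4]/(\xi_1^{k-1}-b_1,\dots,\xi_4^{k-1}-b_4).
$$
Over any algebraically closed field,
\begin{align}\label{dual}
\Delta(\bb)=0\iff L_\bb(\xi)=0\text{ for some $\xi$ with $\xi_i^{k-1}=b_i$ for all $i$}.
\end{align}
Thus $\Delta=0$ is the dual of the surface $\Phi=0$.

\section{The asymptotic formula}\label{sec:asymptotic}

Here we prove Theorem \ref{thm:main}, using the results of \S\S \ref{sec:arch}--\ref{sec:high}.

\subsection{Mean values}

\begin{thm}\label{thm:fourth}
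For $1\leq Q\leq 4n^{1/2}$ one has
$$
\int_{H(\alpha)\leq Q}|E(\alpha)|^4\,d\alpha\ll n^{\eps-1}(Q^{7/2}+Q^2P^2).
$$
\end{thm}

\begin{proof}
Suppose that $(a,q)=1$ and $q(1+n|\beta|)\leq Q$. We have $f(\alpha)=\sum_{x\in\ZZ}W(x)e(\alpha x^k)$. Poisson summation in each residue class modulo $q$ yields
$$
f(a/q+\beta)=q^{-1}\sum_{b\in\ZZ}S(q,a,b)J(\beta,b/q).
$$
The term $b=0$ is $f^*(q,a,\beta)+O(1)$. By Lemma \ref{lem:J}(iii) the terms with $|b|>n^3$ contribute $O(1)$. Hence
$$
f(a/q+\beta)-f^*(q,a,\beta)=\sum_B E_B(q,a,\beta)+O(1),
$$
where $B$ runs over the powers of $2$ in $[1,n^3]$ and
$$
E_B(q,a,\beta):=q^{-1}\sum_{B\leq |b|<2B}S(q,a,b)J(\beta,b/q).
$$
The integrals $J$ do not depend on $a$. We may therefore expand the fourth power and sum over $a$ before taking absolute values. By Proposition \ref{prop:arch},
$$
\sideset{}{^*}\sum_{a \bmod q}|E_B(q,a,\beta)|^4\ll\min\left(\frac{P^2}{B^2},\frac{Q^2}{B^4}\right)\sum_{0<|b_1|,\dots,|b_4|\leq 2B}|T(q,\bb)|.
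$$
For given $q$ the variable $\beta$ lies in an interval of length at most $2Q/(qn)$. Integrating over $\beta$, summing over $q\leq Q$ and applying Theorem \ref{thm:nonarch}, we obtain the bound
$$
n^{\eps-1}Q\min\left(\frac{P^2}{B^2},\frac{Q^2}{B^4}\right)(Q^{1/2}B^4+QB^2)\leq n^{\eps-1}(Q^{7/2}+Q^2P^2).
$$
There are $O(\log n)$ values of $B$, and the term $O(1)$ contributes $O(Q^2/n)$.
\end{proof}

The second estimate is proved in \S \ref{sec:high}.

\begin{thm}\label{thm:high}
One has
$$
\int_{H(\alpha)>P^{4/3}}|f(\alpha)|^K\,d\alpha\ll n^{\eps-1}P^{K-4/3}.
$$
\end{thm}

\subsection{The main theorem}
Put $\eta:=k\delta_k$. Thus $\eta=1/168$, $5/252$, $1/231$ for $k=3,4,5$ respectively.

\begin{prop}\label{prop:minor}
For $s\geq s_k$ one has
$$
\int_{H(\alpha)>P^{1/3}}|g(\alpha)f(\alpha)^s|\,d\alpha\ll n^{\eps-1/2}P^{s-\eta}.
$$
\end{prop}

\begin{proof}
Since $|f|\leq P$, we may assume that $s=s_k$. It is enough to treat the set
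$$
\mathfrak{N}:=\{\alpha : Q<H(\alpha)\leq 2Q\}
$$
for each $Q$ with $P^{1/3}\leq Q\leq 2n^{1/2}$. Let $u:=\min(|f|,|E|)$. If $|f|\geq 2|f^*|$ then $u\geq |f|/2$, so in all cases $|f|^s\ll|f^*|^s+u^s$. By \eqref{gbound} and \eqref{starmoment},
$$
\int_{\mathfrak{N}}|g||f^*|^s\,d\alpha\ll n^{\eps-1/2}P^{s-1/6}.
$$
In view of \eqref{gbound}, it remains to prove
\begin{align}\label{goal}
\int_{\mathfrak{N}}u^s\,d\alpha\ll n^{\eps-1}Q^{1/2}P^{s-\eta}.
\end{align}

Suppose first that $Q\leq P^{4/3}$, so that $Q^{7/2}\leq Q^2P^2$. By \eqref{approx} and Theorem \ref{thm:fourth}, the left side of \eqref{goal} is
$$
\ll n^{\eps-1}Q^{(s-4)/2}Q^2P^2\leq n^{\eps-1}Q^{1/2}P^{s-(s-4)/3}.
$$
This suffices because $s\geq 5$.

Now suppose that $Q>P^{4/3}$. Take $j=2$ if $k=3$, and $j=3$ otherwise. Theorem \ref{thm:fourth}, \eqref{Hua} and Theorem \ref{thm:high} give
\begin{align*}
\int_{\mathfrak{N}}(u/P)^4\,d\alpha&\ll n^{\eps-1}Q^{7/2}P^{-4},\\
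\int_{\mathfrak{N}}(u/P)^{2^j}\,d\alpha&\ll n^{\eps-1}P^{k-j},\\
\int_{\mathfrak{N}}(u/P)^K\,d\alpha&\ll n^{\eps-1}P^{-4/3}.
\end{align*}
Let $\lambda=1/8$, $11/84$, $53/154$ for $k=3,4,5$ respectively. In each case
$$
s=\tfrac17\cdot 4+(\tfrac67-\lambda)2^j+\lambda K.
$$
H\"older's inequality with the weights $\frac17$, $\frac67-\lambda$, $\lambda$ shows that
$$
\int_{\mathfrak{N}}(u/P)^s\,d\alpha\ll n^{\eps-1}Q^{1/2}P^{-4/7+(k-j)(6/7-\lambda)-4\lambda/3}.
$$
The exponent of $P$ in the three cases is
$$
\frac27-\frac7{24}=-\frac1{168},\qquad \frac27-\frac{11}{36}=-\frac5{252},\qquad \frac87-\frac{265}{231}=-\frac1{231}.
$$
This proves \eqref{goal}.
\end{proof}

\begin{lem}\label{lem:series}
For $s\geq s_k$ one has $\mathfrak{S}_{k,s}(n)\asymp 1$.
\end{lem}

\begin{proof}
The estimates preceding \eqref{starmoment} show that the series converges absolutely. It is the product of the $p$-adic densities $\chi_p\geq 0$ of \eqref{equation}, and $\chi_p=1+O(p^{-3/2})$ uniformly in $n$. So we need only check that $\chi_p\gg_p 1$ for each $p$.

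Let $p$ be odd. There are at least $1+(p-1)/k$ residues modulo $p$ that are $k$th powers. By the Cauchy--Davenport theorem, $n-1$ is a sum of $k$ of them. Hence \eqref{equation} has a solution modulo $p$ with $y=1$. If $p=2$ and $k$ is odd, it has a solution modulo $2$ with $x_1=1$. If $p=2$ and $k=4$, it has a solution modulo $8$ with $y=1$ and all $x_i\in\{0,1\}$, because $s\geq 7$. In each case Hensel's lemma, applied to the variable that we have set equal to $1$, gives $\chi_p\geq p^{-3s}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By orthogonality,
$$
R_{k,s}(n)=\int_\TT g(\alpha)f(\alpha)^se(-n\alpha)\,d\alpha.
$$
Proposition \ref{prop:minor} shows that the range $H(\alpha)>P^{1/3}$ can be absorbed into the error term.

The remaining $\alpha$ correspond bijectively to the triples $(q,a \bmod q,\beta)$ with $(a,q)=1$ and $q(1+n|\beta|)\leq P^{1/3}$. Indeed, two different fractions approximating the same $\alpha$ this well would give $1\leq|aq'-a'q|\leq 2P^{2/3}/n$. These $\alpha$ form a set of measure $O(P^{2/3}/n)$, on which \eqref{approx} gives
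$$
gf^s-g^*(f^*)^s\ll n^{1/2+\eps}P^{s-5/6}.
$$
Replacing $gf^s$ by $g^*(f^*)^s$ thus costs $O(n^{\eps-1/2}P^{s-1/6})$. By \eqref{gbound} and \eqref{starmoment}, we may then drop the condition $q(1+n|\beta|)\leq P^{1/3}$ at the same cost. What results is
$$
\mathfrak{S}_{k,s}(n)\int_\RR I_2(\beta)I_k(\beta)^se(-n\beta)\,d\beta.
$$
By Fourier inversion the integral is the value at $n$ of the convolution of $\frac12t^{-1/2}$ with $s$ copies of $\frac1kt^{1/k-1}$ on $t>0$. This value is
$$
\frac{\Gamma(3/2)\Gamma(1+1/k)^s}{\Gamma(1/2+s/k)}n^{s/k-1/2}.
$$
Lemma \ref{lem:series} completes the proof.
\end{proof}

\section{Archimedean bounds}\label{sec:arch}

The result needed in \S \ref{sec:asymptotic} is the following.

\begin{prop}\label{prop:arch}
If $q(1+n|\beta|)\leq Q\leq 4n^{1/2}$ and $b\neq 0$, then
$$
q^{-1/2}J(\beta,b/q)\ll\min\left(\frac{P^{1/2}}{|b|^{1/2}},\frac{Q^{1/2}}{|b|}\right).
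$$
\end{prop}

\begin{lem}\label{lem:J}
Let $|\beta|\leq 1$ and $\theta\neq 0$. Then
\begin{enumerate}
\item[(i)] $J(\beta,\theta)\ll(P/|\theta|)^{1/2}$;
\item[(ii)] $J(\beta,\theta)\ll|\theta|^{-1}$ if $|\theta|\geq 2k|\beta|(2P)^{k-1}$;
\item[(iii)] $J(\beta,\theta)\ll n^2\theta^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The weight $W$ has total variation $2$, so the usual first and second derivative tests \cite[Lemmas 4.2 and 4.4]{Titchmarsh} apply. Split $[0,2P]$ into the interval where $2k|\beta|x^{k-1}\leq|\theta|$ and its complement.

On the first interval the derivative of the phase is monotone and at least $|\theta|/2$ in absolute value. The contribution is therefore
$$
\ll\min(P,|\theta|^{-1})\leq(P/|\theta|)^{1/2}.
$$
On the complement, which is empty under the hypothesis of (ii), the second derivative has absolute value $\gg|\theta|/P$. This proves (i) and (ii).

For (iii), integrate by parts twice and note that the second derivative of $W(x)e(\beta x^k)$ is $O(P^{2k-2})$.
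\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arch}]
The first bound is Lemma \ref{lem:J}(i). It implies the second when $|b|\leq k2^kQ/P$. For larger $|b|$ we have
$$
|b/q|\geq k2^kn|\beta|/P=2k|\beta|(2P)^{k-1},
$$
and Lemma \ref{lem:J}(ii) gives the bound $q^{1/2}/|b|\leq Q^{1/2}/|b|$.
\end{proof}

\section{Nonarchimedean bounds}\label{sec:nonarch}

\subsection{Main result}
For $B\geq 1$ let
$$
\mathcal{B}:=\{\bb\in\ZZ^4 : 0<|b_i|\leq B\text{ for all }i\}.
$$

\begin{thm}\label{thm:nonarch}
For $Q,B\geq 1$ one has
$$
\sum_{q\leq Q}\frac1q\sum_{\bb\in\mathcal{B}}|T(q,\bb)|\ll(QB)^\eps(Q^{1/2}B^4+QB^2).
$$
\end{thm}

The factor $(q,b)$ in \eqref{HuaS} is too large for us on the dual surface, so we first sharpen it.

\begin{lem}\label{lem:S}
If $(a,q)=1$, then $S(q,a,b)\ll q^{1/2+\eps}(q,b)^{1/2}$. Consequently
\begin{align}\label{Ttrivial}
T(q,\bb)\ll q^{1+\eps}\prod_{i=1}^4(q,b_i)^{1/2}.
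\end{align}
\end{lem}

\begin{proof}
By \eqref{CRT} it suffices to prove
$$
|S(p^j,a,b)|\leq C_\eps p^{j(1/2+\eps)}(p^j,b)^{1/2}.
$$
We use induction on $j$. Put $\tau:=v_p(k)$. If $v_p(b)\leq\tau$, the claim follows from \eqref{HuaS}. If $v_p(b)>\tau$ and $j\leq 2\tau+1$, then either $j=1$ or $p^j\leq k^3$, and the trivial bound $p^j$ is enough.

Suppose then that $v_p(b)>\tau$ and $j\geq 2\tau+2$. Replacing $x$ by $x+p^{j-\tau-1}z$ multiplies the summand by
$$
e\left(\frac{z(kax^{k-1}+b)}{p^{\tau+1}}\right).
$$
When $p\nmid x$ we have $v_p(kax^{k-1}+b)=\tau$. Averaging over $0\leq z<p$ shows that these $x$ contribute nothing. Hence
$$
S(p^j,a,b)=\sum_{y \bmod p^{j-1}}e(ap^{k-j}y^k+bp^{1-j}y).
$$
If $j\leq k$, this is $p^{j-1}$ when $p^{j-1}\mid b$ and is zero otherwise, which is acceptable. If $j>k$, it vanishes unless $p^{k-1}\mid b$, and then equals $p^{k-1}S(p^{j-k},a,b/p^{k-1})$. The claim follows from the inductive hypothesis, because
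$$
p^{k-1}p^{(j-k)/2}(p^{j-k},b/p^{k-1})^{1/2}=p^{(j-1)/2}(p^{j-1},b)^{1/2}.
$$
\end{proof}

\subsection{Points on the dual surface}

\begin{lem}\label{lem:dual}
For every $q\geq 1$ one has
$$
\sum_{\substack{\bb\in\mathcal{B}\\ \Delta(\bb)=0}}\prod_{i=1}^4(q,b_i)^{1/2}\ll(qB)^\eps B^2.
$$
\end{lem}

\begin{proof}
Every nonzero integer can be written uniquely as $b=\pm tdc^{k-1}$ with $t,d,c\geq 1$, where all prime factors of $t$ divide $k-1$, the product $dc$ is prime to $k-1$, and $d$ is free of $(k-1)$st powers. Write $d=d(b)$.

Suppose that $\bb\in\mathcal{B}$ and $\Delta(\bb)=0$. Choose nonzero algebraic numbers $\xi_i$ as in \eqref{dual}. Let $\mathcal{K}$ be the field generated over $\QQ$ by the $(k-1)$st roots of unity. The absolute Galois group of $\mathcal{K}$ acts on each $\xi_i$ through a character, and eigenvectors with distinct characters are linearly independent over $\mathcal{K}$. The relation $L_\bb(\xi)=0$ therefore shows that for each $i$ there is a $j\neq i$ with $\xi_i/\xi_j\in\mathcal{K}$. Primes not dividing $k-1$ are unramified in $\mathcal{K}$, so this implies $d(b_i)=d(b_j)$. Thus the four indices can be split into two pairs, on each of which $d(b_i)$ is constant. Our sum is consequently at most
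$$
3\Big(\sum_{d\leq B}\rho(d)^2\Big)^2,\qquad\text{where}\quad\rho(d):=\sum_{\substack{0<|b|\leq B\\ d(b)=d}}(q,b)^{1/2}.
$$

For $\kappa\geq 1$ and $C>0$ we have
$$
\sum_{c\leq C}(q,c)^\kappa\leq\sum_{h\mid q,\ h\leq C}h^\kappa\frac{C}{h}\ll q^\eps C^\kappa.
$$
Apply this with $\kappa=(k-1)/2$ and $C=(B/(td))^{1/(k-1)}$, using the inequality $(q,b)\leq t(q,d)(q,c)^{k-1}$. Since there are $O(B^\eps)$ values of $t$, we get
$$
\rho(d)\ll(qB)^\eps(q,d)^{1/2}(B/d)^{1/2}.
$$
Finally $\sum_{d\leq B}(q,d)/d\ll(qB)^\eps$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonarch}}
By \eqref{Ttrivial} and Lemma \ref{lem:dual}, the vectors with $\Delta(\bb)=0$ contribute $O((QB)^\eps QB^2)$.

Fix $\bb\in\mathcal{B}$ with $\Delta(\bb)\neq 0$. Write $q=q_1q_2$, where $q_1$ is prime to $k\Delta(\bb)$ and every prime factor of $q_2$ divides $k\Delta(\bb)$. Since $\Delta(\bb)\ll B^{O(1)}$, there are $O((QB)^\eps)$ possibilities for $q_2\leq Q$. Theorem \ref{thm:unram} below gives $T(q_1,\bb)\ll q_1^{1/2+\eps}$. Using \eqref{Ttrivial} for $q_2$ and summing over $q_1\leq Q/q_2$, we find
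$$
\sum_{q\leq Q}\frac{|T(q,\bb)|}{q}\ll Q^{1/2+\eps}\sum_{q_2}\Big(\frac1{q_2}\prod_{i=1}^4(q_2,b_i)\Big)^{1/2}.
$$
Comparing valuations shows that the quantity in parentheses is at most
$$
m(\bb):=\frac{|b_1b_2b_3b_4|}{\mathrm{lcm}(b_1,b_2,b_3,b_4)}.
$$
It remains to check that $\sum_{\bb\in\mathcal{B}}m(\bb)^{1/2}\ll B^{4+\eps}$. This sum is at most
$$
16B^{4+4\eps}\sum_{b_1,\dots,b_4\geq 1}\frac{m(\bb)^{1/2}}{(b_1b_2b_3b_4)^{1+\eps}}.
$$
The last series is an Euler product, whose factor at $p$ is
$$
\sum_{e_1,\dots,e_4\geq 0}p^{-(1/2+\eps)(e_1+\dots+e_4)-\frac12\max_ie_i}=1+4p^{-1-\eps}+O(p^{-3/2}).
$$
It therefore converges. \qed

\section{The unramified computation}\label{sec:unram}

\begin{thm}\label{thm:unram}
Suppose that $p\nmid k\Delta(\bb)$. Then $T(p,\bb)\ll p^{1/2}$, and $T(p^j,\bb)=0$ for $j\geq 2$.
\end{thm}

\begin{proof}
The surface $\Phi=0$ in $\mathbb{P}^3$ is smooth over $\FF_p$, and $L_\bb$ is nonzero modulo $p$ by \eqref{dual}. The plane curve $\Phi=L_\bb=0$ is also smooth. Indeed, at a singular point over $\overline{\FF}_p$ the two gradients would be proportional. After scaling, the point would satisfy $x_i^{k-1}=b_i$ and $L_\bb(\xx)=0$, contradicting \eqref{dual}.

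Let $N_1$ and $N_2$ be the numbers of $\FF_p$-points on the surface and on the curve. By the Riemann hypothesis for smooth hypersurfaces \cite[Th\'eor\`eme 8.1]{Deligne},
$$
N_1=p^2+O(p),\qquad N_2=p+O(p^{1/2}).
$$
Execute the sum over $a$ in $T(p,\bb)$, and group the nonzero $\xx$ into lines through the origin. Since $\sum_\xx e(L_\bb(\xx)/p)=0$, this gives
$$
T(p,\bb)=\frac1p\sum_{\substack{\xx\in\FF_p^4\\ \Phi(\xx)=0}}e\left(\frac{L_\bb(\xx)}{p}\right)=\frac{1+pN_2-N_1}{p}\ll p^{1/2}.
$$

Now let $j\geq 2$. Averaging over the translations $a\mapsto a+p^{j-1}a'$ and $\xx\mapsto\xx+p^{j-1}\xx'$ restricts the sum defining $T(p^j,\bb)$ to terms with
$$
\Phi(\xx)\equiv 0,\qquad a\nabla\Phi(\xx)+\nabla L_\bb\equiv 0\pmod p.
$$
Such an $\xx$ is nonzero modulo $p$, and $L_\bb(\xx)\equiv-ka\Phi(\xx)\equiv 0$ by Euler's identity. It would thus define a singular point of the curve. Hence no terms remain.
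\end{proof}

\section{The high moment}\label{sec:high}

\subsection{Progressions and boxes}
We now prove Theorem \ref{thm:high}. Put
$$
M:=P^{1/3}/20,\qquad Y:=P/M,
$$
and let $\mathcal{P}$ be the set of primes in $(M,2M]$, so that $|\mathcal{P}|\gg M/\log P$. In this section a \emph{pair} $(p,r)$ consists of a prime $p\in\mathcal{P}$ and an integer $1\leq r\leq P$ with $p\nmid r$. The nonconstant coefficients of $\alpha(r+py)^k$, as a polynomial in $y$, form the point $\theta(\alpha,p,r)\in\TT^k$ with coordinates
$$
\theta_j(\alpha,p,r):=\binom kj\alpha p^jr^{k-j}\qquad(1\leq j\leq k).
$$
Partition $\TT^k$ into \emph{boxes} $\Omega$ whose $j$th side has length $1/\lceil Y^j\rceil$. Let
$$
F(\theta):=\max_I\Big|\sum_{y\in I}e(\theta_1y+\dots+\theta_ky^k)\Big|,
$$
where $I$ runs over the intervals of integers contained in $[-Y,Y]$.

\begin{lem}\label{lem:boxes}
One has $\sum_\Omega\sup_{\theta\in\Omega}F(\theta)^K\ll Y^{K+\eps}$.
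\end{lem}

\begin{proof}
Let $F_0$ denote the sum over all $|y|\leq Y$. Detecting the condition $y\in I$ by orthogonality gives
$$
F(\theta)\ll\int_\TT|F_0(\theta_1+\gamma,\theta_2,\dots,\theta_k)|\min(Y,\|\gamma\|^{-1})\,d\gamma.
$$
Minkowski's inequality and \eqref{VMVT} then yield $\int_{\TT^k}F^K\ll Y^{K/2+\eps}$. By partial summation, $F(\theta)\ll F(\theta')$ whenever $\theta$ and $\theta'$ lie in one box. Each box has volume $\gg Y^{-K/2}$, and the lemma follows.
\end{proof}

\subsection{Spacing}
We must bound how often $\theta(\alpha,p,r)$ falls in a given box. Two applications of the next lemma will accomplish this.

\begin{lem}\label{lem:descent}
Let $(p,r)$ be a pair, let $\ell\geq 1$, and let $0<A<Y/(4M)$. If $\gamma\in\RR$ satisfies
$$
\|\gamma p^jr^{\ell-j}\|\leq AY^{-j}\qquad(1\leq j\leq\ell),
$$
then $\|\gamma p\|\leq ApP^{-\ell}$.
\end{lem}

\begin{proof}
The case $j=\ell$ lets us write $\gamma=up^{-\ell}+z$ with $u\in\ZZ$ and $|z|\leq A(pY)^{-\ell}$. Since $r\leq P\leq pY$, we have $|zp^jr^{\ell-j}|\leq AY^{-j}$. Taking $j=\ell-i$, we deduce that
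$$
\|ur^ip^{-i}\|\leq 2A/Y<1/p\qquad(1\leq i\leq\ell-1).
$$
If $p^{i-1}\mid u$, then $ur^ip^{-i}$ lies in $p^{-1}\ZZ$ and so must be an integer. As $p\nmid r$, this gives $p^i\mid u$. By induction $p^{\ell-1}\mid u$, whence $\|\gamma p\|\leq p|z|\leq ApP^{-\ell}$.
\end{proof}

\begin{lem}\label{lem:samepair}
Let $(p,r)$ be a pair and $\Omega$ a box. Let $\mathfrak{a}\subset\TT$ be a measurable set, no two distinct elements of which differ by a multiple of $1/p$. Then
$$
\mathrm{meas}\{\alpha\in\mathfrak{a} : \theta(\alpha,p,r)\in\Omega\}\ll 1/n.
$$
\end{lem}

\begin{proof}
Let $\alpha$ and $\alpha_0$ belong to this set. Lemma \ref{lem:descent} applies with $\ell=k$, $A=k!$ and $\gamma=k!(\alpha-\alpha_0)$. It shows that $\alpha-\alpha_0$ is within $1/n$ of a multiple of $1/(k!p)$. The image of our set in $\RR/p^{-1}\ZZ$ is thus covered by $k!$ intervals of length $2/n$. The projection is injective on $\mathfrak{a}$, so the result follows.
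\end{proof}

To compare different pairs, put $X:=6k\cdot k!\,PM^2$ and
$$
\nu(\alpha,p):=\#\{N\in p\ZZ : 0<|N|\leq X,\ \|\alpha N\|\leq X/n\}.
$$

\begin{lem}\label{lem:otherpairs}
Suppose that $\theta(\alpha,p,r)\in\Omega$. Then there are at most $1+\nu(\alpha,p)$ pairs $(p',r')$ such that $\theta(\alpha',p',r')\in\Omega$ for some $\alpha'\in\TT$.
\end{lem}

\begin{proof}
Given such a pair, put $D:=pr'-p'r$. For $1\leq j\leq k-1$ consider the integral linear form
$$
\Lambda_j(\theta):=(j+1)r'\theta_{j+1}-(k-j)p'\theta_j.
$$
The integer $c_j:=(j+1)\binom{k}{j+1}=(k-j)\binom kj$ divides $k!$, and
$$
\Lambda_j(\theta(\alpha',p',r'))=0,\qquad\Lambda_j(\theta(\alpha,p,r))=c_j\alpha Dp^jr^{k-1-j}.
$$
Since both points lie in $\Omega$,
$$
\|c_j\alpha Dp^jr^{k-1-j}\|\leq kPY^{-j-1}+2kMY^{-j}=3kMY^{-j}.
$$
Apply Lemma \ref{lem:descent} with $\ell=k-1$, $\gamma=k!\alpha D$ and $A=3k\cdot k!\,M$. The condition $A<Y/(4M)$ holds because $12k\cdot k!\leq 7200<20^3$. We obtain $\|\alpha k!pD\|\leq X/n$. Moreover $|k!pD|\leq 4k!PM^2\leq X$. So $D$, which may be zero, takes at most $1+\nu(\alpha,p)$ values.

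The congruence $p'r\equiv-D\pmod p$ determines $p'$ modulo $p$. As $M<p'\leq 2M$ and $p>M$, it determines $p'$. Then $D$ determines $r'$ as well.
\end{proof}

\begin{lem}\label{lem:goodprimes}
There is a constant $C_0$ with the following property. If $H(\alpha)>P^{4/3}$, then $\nu(\alpha,p)\leq C_0\log P$ for at least half of the primes $p\in\mathcal{P}$.
\end{lem}

\begin{proof}
The lattice $\{(N,n(\alpha N-a)) : N,a\in\ZZ\}$ has covolume $n$, and its nonzero vectors have length $\gg H(\alpha)$. Since $X\asymp P^{5/3}$ and $n\geq P^3$, the number of its points in $[-X,X]^2$ is
$$
\ll 1+\frac{X}{H(\alpha)}+\frac{X^2}{n}\ll P^{1/3}.
$$
An integer $N$ with $0<|N|\leq X$ has $O(1)$ prime factors in $\mathcal{P}$. Hence
$$
\sum_{p\in\mathcal{P}}\nu(\alpha,p)\ll M\ll|\mathcal{P}|\log P,
$$
which implies the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:high}}
By Parseval's identity the set where $|f|<2Y$ contributes
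$$
\ll Y^{K-2}P\ll P^{(2K-1)/3}\leq P^{K-k-4/3},
$$
the last step because $K\geq 3(k+1)$. It remains to treat
$$
\mathfrak{m}:=\{\alpha : H(\alpha)>P^{4/3},\ |f(\alpha)|\geq 2Y\}.
$$
Let $\mathfrak{m}_p$ be the subset of $\mathfrak{m}$ where $\nu(\alpha,p)\leq C_0\log P$. By Lemma \ref{lem:goodprimes},
\begin{align}\label{averagep}
\int_{\mathfrak{m}}|f|^K\,d\alpha\ll\frac{\log P}{M}\sum_{p\in\mathcal{P}}\int_{\mathfrak{m}_p}|f|^K\,d\alpha.
\end{align}

Fix $p\in\mathcal{P}$ and set
$$
h_r(\alpha):=\sum_{\substack{1\leq x\leq P\\ x\equiv r \bmod p}}e(\alpha x^k),\qquad h:=\sum_{r=1}^{p-1}h_r.
$$
Since $|f-h|\leq Y$, we have $|f|\leq 2|h|$ on $\mathfrak{m}$. Also $h_r(\alpha+i/p)=e(ir^k/p)h_r(\alpha)$ for $i\in\ZZ$. A residue modulo $p$ has at most $k$ roots of order $k$, so orthogonality and Cauchy's inequality give
$$
\sum_{i \bmod p}|h(\alpha+i/p)|^2\leq kp\sum_{r=1}^{p-1}|h_r(\alpha)|^2.
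$$
Raising this to the power $K/2$ and applying H\"older's inequality, we get
\begin{align}\label{orbit}
\sum_{i \bmod p}|h(\alpha+i/p)|^K\ll M^{K-1}\sum_{r=1}^{p-1}|h_r(\alpha)|^K.
\end{align}
For any pair $(p,r)$ the substitution $x=r+py$ shows that $|h_r(\alpha)|\leq F(\theta(\alpha,p,r))$. Every nonzero class modulo $p$ has $\gg Y$ representatives $r$ in $[1,P]$. The right side of \eqref{orbit} is therefore
$$
\ll\frac{M^{K-1}}{Y}\sum_{\substack{1\leq r\leq P\\ p\nmid r}}F(\theta(\alpha,p,r))^K.
$$

From each coset of $p^{-1}\ZZ/\ZZ$ that meets $\mathfrak{m}_p$, select the element of $\mathfrak{m}_p$ that is least in $[0,1)$. These elements form a measurable set $\mathfrak{a}_p\subset\mathfrak{m}_p$, whose translates by multiples of $1/p$ cover $\mathfrak{m}_p$. Integrate \eqref{orbit} over $\mathfrak{a}_p$ and insert the result in \eqref{averagep}. This yields
$$
\int_{\mathfrak{m}}|f|^K\,d\alpha\ll\frac{M^{K-2}\log P}{Y}\sum_\Omega\mu(\Omega)\sup_{\theta\in\Omega}F(\theta)^K,
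$$
where
$$
\mu(\Omega):=\sum_{(p,r)}\mathrm{meas}\{\alpha\in\mathfrak{a}_p : \theta(\alpha,p,r)\in\Omega\}.
$$
If $\mu(\Omega)\neq 0$, then $\Omega$ contains a point $\theta(\alpha,p,r)$ with $\alpha\in\mathfrak{m}_p$. By Lemma \ref{lem:otherpairs}, only $O(\log P)$ pairs then contribute to $\mu(\Omega)$. By Lemma \ref{lem:samepair}, each contributes $O(1/n)$. Lemma \ref{lem:boxes} now gives
$$
\int_{\mathfrak{m}}|f|^K\,d\alpha\ll n^{\eps-1}M^{K-2}Y^{K-1}=n^{\eps-1}\frac{P^{K-1}}{M}\ll n^{\eps-1}P^{K-4/3}.
$$
This proves Theorem \ref{thm:high}. \qed

\end{document}
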